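\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\KT}{\mathrm{KT}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\card}{\operatorname{card}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}

\begin{document}

\title[Nuclear algebras and their opposites]{Simple Separable Nuclear C*-Algebras Not Isomorphic to Their Opposites, with Arbitrary K-Theory and Traces}
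\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a simple separable unital AH algebra which is not isomorphic to its opposite algebra. We then show that the $K_0$-group with the class of the unit, the $K_1$-group, the nonempty tracial state space, and the pairing can be prescribed at will. Every such invariant is realized by uncountably many simple separable unital nuclear C*-algebras which satisfy the Universal Coefficient Theorem and are not even Morita equivalent to their opposites.
\end{abstract}

\maketitle

\section{Introduction}

The invariants used to classify simple nuclear C*-algebras do not change when the multiplication is reversed. For a unital C*-algebra $A$, put
\[
\KT(A)=\bigl(K_0(A),[1_A],K_1(A),\T(A),\lambda_A\bigr),
\]
where $\T(A)$ is the tracial state space and $\lambda_A\colon K_0(A)\to\operatorname{Aff}(\T(A))$ is the pairing. This is the Elliott invariant without the positive cone. It classifies the simple separable unital nuclear C*-algebras which absorb the Jiang-Su algebra $Z$ and satisfy the Universal Coefficient Theorem (UCT); see \cite{CGSTW}. Each of these is therefore isomorphic to its opposite algebra. The known counterexamples to classification without $Z$-stability are detected by invariants, such as the stable rank and the Cuntz semigroup, which again agree on $A$ and $A^{\op}$. It has remained open whether every simple separable nuclear C*-algebra is isomorphic to its opposite.

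Connes \cite{Cn} found factors not isomorphic to their opposites, and Phillips \cite{Ph} obtained a simple separable C*-algebra with this property. Phillips and Viola gave an exact example in \cite{PV1}. In \cite{PV2} they gave uncountably many, all $Z$-stable and satisfying the UCT, with many possible K-groups and tracial state spaces. Their K-groups are $\Z[\frac1q]$-modules for a prime $q\equiv3\pmod4$. All these algebras are distinguished from their opposites by a noninjective von Neumann algebra, so none is nuclear. In the nuclear setting, there are simple examples for the equivariant problem, due to Dadarlat, Hirshberg, and Phillips \cite{DHP}, and nonseparable simple examples under an additional set theoretic axiom, due to Farah and Hirshberg \cite{FH}.

Here we settle the separable nuclear problem. Theorem~\ref{T_AH} gives a simple unital AH algebra $A$, with a unique tracial state, for which there is no unital homomorphism $A^{\op}\to A$. We then determine which K-theory and traces are possible in the stably finite case. Call $(G_0,u,G_1,\Delta,\lambda)$ an \emph{abstract invariant} if $G_0$ and $G_1$ are countable abelian groups, $u\in G_0$, $\Delta$ is a nonempty metrizable Choquet simplex, and $\lambda\colon G_0\to\operatorname{Aff}(\Delta)$ is a homomorphism with $\lambda(u)=1$. For every separable unital $A$ with a tracial state, $\KT(A)$ is of this form. Theorems~\ref{T_Range} and~\ref{T_Morita} show that \emph{every} abstract invariant is realized by uncountably many simple unital approximately subhomogeneous (ASH) algebras which are not Morita equivalent to their opposites. These algebras are nuclear and satisfy the UCT. They include algebras with the Elliott invariant of $Z$. This answers Questions 7.2, 7.3, and 7.5 of \cite{PV2}.

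By classification, our algebras cannot be $Z$-stable, unlike those of \cite{PV2}. We do not prescribe the positive cone of $K_0$ in general, and we do not obtain stable rank one or real rank zero.

The obstruction is topological. A Massey product gives a vector bundle which cannot be matched with its dual, even over a correspondence of nonzero degree. We carry this asymmetry to a simple direct limit by twisting point evaluations with line bundles, following Villadsen \cite{Vi}. Such limits were used to obstruct unital embeddings in \cite{DHTW}. The device in Lemma~\ref{L_Persist}, in which an Euler class forces the off diagonal blocks of finitely many elements to vanish together, is taken from the work of Elliott, Li, and Niu on the generator problem \cite{ELN}, which builds on work of Toms \cite{To}. The cohomology operation we use is an instance of the Bianchi-Massey tensor of Crowley and Nordstr\"om \cite{CN}. To prescribe the invariant, we attach the twisted homogeneous algebras to the models of \cite{El,GLN} along mapping cylinders of dimension drop type, in such a way that their K-theory disappears in the limit.

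Section~\ref{S_Pre} fixes conventions. Section~\ref{S_Obs} develops the obstruction, and is all that is needed for the AH example. Section~\ref{S_Con} introduces the building blocks for the general case, and Section~\ref{S_Main} constructs the maps between them. The theorems are proved in Section~\ref{S_Thm}, and Section~\ref{S_Q} lists some questions.

\section{Preliminaries}\label{S_Pre}

Manifolds are smooth, second countable, and without boundary. They need not be compact. Closed manifolds are taken to be connected. Cohomology has real coefficients. Vector bundles are complex and Hermitian unless otherwise stated, and we usually suppress pullbacks along coordinate projections. For a vector bundle $P$ over a compact space, $\End(P)$ is the C*-algebra of continuous bundle endomorphisms. Transposition identifies $\End(P)^{\op}$ with $\End(P^*)$, where $P^*$ is the dual bundle.

Representations are unital, and $\tr$ is the normalized trace on a matrix algebra. Tracial states on $A$ are extended to $M_j(A)$ without normalization. An element of a unital C*-algebra is full exactly when no irreducible representation annihilates it. In a simple unital direct limit, an element with nonzero image in the limit becomes full at a finite stage.

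\begin{definition}
A \emph{test} is a triple $(B,F,\ep)$ in which $B$ is a separable unital C*-algebra, $F\subseteq B$ is finite, and $\ep>0$. A map $\ph$ on $B$ is \emph{$(F,\ep)$-multiplicative} if it is unital and completely positive and $\|\ph(ab)-\ph(a)\ph(b)\|<\ep$ for all $a,b\in F$.
\end{definition}

\begin{lemma}\label{L_Approx}
Let $B$ be a separable unital C*-algebra.
\begin{enumerate}
\item Let $\Omega$ be a point-norm open set of unital completely positive maps $B\to M_r$ which contains all unital homomorphisms. Then there are $F$ and $\ep$ such that $\Omega$ contains all $(F,\ep)$-multiplicative maps $B\to M_r$.
\item Suppose that $B$ is nuclear and has a unital homomorphism to a unital direct limit $\varinjlim D_k$. Then for all $F$ and $\ep$, and all large $k$, there is an $(F,\ep)$-multiplicative map $B\to D_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because the unital completely positive maps $B\to M_r$ form a compact space. For (2), approximately factor the homomorphism through a matrix algebra by unital completely positive maps. The map out of the matrix algebra lifts approximately to $D_k$ for large $k$, by lifting its Choi matrix approximately and normalizing.
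\end{proof}

\begin{remark}\label{R_Simple}
Suppose we construct a unital direct system of separable C*-algebras $A_k$ inductively, and at infinitely many steps we may choose a finite set $S$ of nonzero positive elements of $A_k$ and make their images full in $A_{k+1}$. Then we can make the limit simple. Indeed, list the elements $(a-\frac12)_+$, where $a$ runs through countable dense subsets of the sets $(A_l)_+$, and treat each at some later step, provided its image is still nonzero. Every nonzero ideal of the limit contains the nonzero image of one of these elements.
\end{remark}

Let $X$ be a manifold, and let $a,b\in H^*(X)$ be homogeneous classes of even degree with $a^2=ab=b^2=0$. Choose closed forms $\alpha,\beta$ representing them, and forms $\gamma_1,\gamma_2$ with $d\gamma_1=\alpha^2$ and $d\gamma_2=\alpha\beta$. The Massey product $\langle a,a,b\rangle$ is the class of $\gamma_1\beta-\alpha\gamma_2$, and is well defined modulo $aH^*(X)+bH^*(X)$. Multiplication by $b$ annihilates this ideal. Therefore
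\[
\mu(a,b)=b\cdot\langle a,a,b\rangle\in H^{2\deg(a)+2\deg(b)-1}(X)
\]
is a single class, natural for continuous maps of manifolds. Replacing $(\beta,\gamma_2)$ with $(-\beta,-\gamma_2)$ shows that
\begin{equation}\label{E_Even}
\mu(a,-b)=\mu(a,b).
\end{equation}

\section{Obstructed vector bundles}\label{S_Obs}

\begin{definition}
Let $(B,F,\ep)$ be a test. A vector bundle $V$ over a manifold $X$ \emph{passes} the test if there are $(F,\ep)$-multiplicative maps $\ph_x\colon B\to L(V_x)$, for $x\in X$, with $x\mapsto\ph_x(b)$ continuous for every $b\in B$. A vector bundle $P$ over a closed manifold $Y$ is \emph{obstructed} for the test if there is a nonzero class $c\in H^*(Y)$ such that $f^*c=0$ whenever $X$ is a manifold, $f\colon X\to Y$ is continuous, and $f^*P$ passes the test.
\end{definition}

If $P$ is obstructed, then taking $f=\mathrm{id}$ shows that there is no $(F,\ep)$-multiplicative map $B\to\End(P)$. If $B$ has no representation of dimension $\rank(P)$, then $P$ is obstructed for some test $(B,F,\ep)$: use $c=1$ and Lemma~\ref{L_Approx}(1) with $\Omega=\varnothing$.

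\begin{lemma}\label{L_Persist}
Let $P$ and $W$ be vector bundles over a closed manifold $Y$, with $P$ obstructed for $(B,F,\ep)$. Let $M\geq\card(F)\rank(P)\rank(W)$, and let $L$ be a line bundle over $(S^2)^M$ with $c_1(L)^M\neq0$. Then the bundle $P'=P\oplus(W\otimes L)$ over $Y\times(S^2)^M$ is obstructed for $(B,F,\ep)$.
\end{lemma}

\begin{proof}
Let $c$ be an obstructing class for $P$. Put $G=\Hom(P,W\otimes L)^{\oplus\card(F)}$ and $d=\rank(G)\leq M$. The Euler class $e(G)$ is a monic polynomial of degree $d$ in $c_1(L)$ with coefficients in $H^*(Y)$. So $c'=c\cdot e(G)$ is nonzero, by the K\"unneth formula.

Let $f\colon X\to Y\times(S^2)^M$, and suppose that $f^*P'$ passes the test by means of $(\ph_x)_{x\in X}$. Let $p$ be the projection onto $f^*P$. The formula
\[
s(x)=\bigl((1-p)\ph_x(b)p\bigr)_{b\in F}
\]
defines a section of $f^*G$. Thus $f^*e(G)$ vanishes on the open set $U_1$ where $s\neq0$. Let $U_0$ be the open set on which the compression $p\ph_x(\cdot)p$ is $(F,\ep)$-multiplicative. Since $P$ is obstructed, $f^*c$ vanishes on $U_0$.

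If $s(x)=0$, then $p\ph_x(a)p\ph_x(b)p=p\ph_x(a)\ph_x(b)p$ for $a,b\in F$, so $x\in U_0$. Hence $X=U_0\cup U_1$. The classes $f^*c$ and $f^*e(G)$ come from $H^*(X,U_0)$ and $H^*(X,U_1)$, so their product $f^*c'$ comes from $H^*(X,X)=0$.
\end{proof}

The next lemma is the source of all the asymmetry in this paper.

\begin{lemma}\label{L_Chiral}
There are a closed manifold $Y_0$, a vector bundle $P_0$ over $Y_0$, and a nonzero class $w\in H^{54}(Y_0)$ with the following property. Let $t\geq1$ and $P=\C^t\otimes P_0$. If $X$ is a manifold, $f,g\colon X\to Y_0$ are continuous, and $f^*P\cong g^*P^*\otimes Q$ for a line bundle $Q$, then $f^*w=0$.
\end{lemma}

\begin{proof}
For $i,j\geq1$, pull back the real tangent bundle of $S^{2i+2j}$ along a degree one map $S^{2i}\times S^{2j}\to S^{2i+2j}$. Let $N_{i,j}$ be the sphere bundle of this pullback, a closed oriented manifold of dimension $4(i+j)-1$. Let $\alpha$ and $\beta$ be the pullbacks to $N_{i,j}$ of the normalized volume forms of $S^{2i}$ and $S^{2j}$, with classes $a$ and $b$. Then $\alpha^2=\beta^2=0$. The Euler class of the bundle is twice the top class of the base. So a suitable multiple $\gamma$ of a global angular form satisfies $d\gamma=\alpha\beta$ and has nonzero integral over the fibers. Thus $\mu(a,b)$ is defined, and is represented by $-\alpha\beta\gamma$, which has nonzero integral over $N_{i,j}$.

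Set $Y_0=N_{2,3}\times N_{4,5}$, which has dimension $19+35=54$. We get rational classes $a,b,a',b'$ on $Y_0$, of degrees $4,6,8,10$, with $\mu(a,b)\mu(a',b')\neq0$. Let $w$ be a nonzero real multiple of this top degree class which is rational. Since the Chern character is a rational isomorphism, there are a vector bundle $P_0$ and an integer $m\geq1$ such that
\[
\ch(P_0)=\rank(P_0)+m(a+b+a'+b'+w).
\]

Suppose that $f^*P\cong g^*P^*\otimes Q$. Since $c_1(P)=0$ in real cohomology, we get $c_1(Q)=0$. So $f^*\ch(P)=g^*\ch(P^*)$. Passing to the dual multiplies the degree $2k$ part of the Chern character by $(-1)^k$. Therefore
\[
g^*a=f^*a,\quad g^*b=-f^*b,\quad g^*a'=f^*a',\quad g^*b'=-f^*b',\quad g^*w=-f^*w.
\]
The first four equations, naturality of $\mu$, and (\ref{E_Even}) give $g^*w=f^*w$. Hence $f^*w=0$.
\end{proof}

We fix $Y_0$ and $P_0$ from now on, and set $r_0=\rank(P_0)$.

\begin{proposition}\label{P_Seed}
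Let $1\leq t'\leq t$. Let $B$ be a separable unital C*-algebra with a surjection onto $\End(\C^t\otimes P_0)$ through which every irreducible representation of dimension at most $tr_0$ factors. Then $\C^{t'}\otimes P_0$ is obstructed for some test $(B^{\op},F,\ep)$.
\end{proposition}

\begin{proof}
If $t'<t$, then $B^{\op}$ has no representation of dimension $t'r_0$, and we are done. So let $t'=t$, $P=\C^t\otimes P_0$, and $r=tr_0$. Give $P$ a smooth structure. A unital homomorphism $B^{\op}\to M_r$ amounts to a point $y\in Y_0$ and an isomorphism $L(P^*_y)\to M_r$. These homomorphisms thus form a compact manifold $\mathcal R$, a principal $PU(r)$-bundle over $Y_0$.

Choose finitely many smooth sections in $\End(P^*)$ which span every fiber and include scalar functions embedding $Y_0$ in a Euclidean space. Lift them to $d_1,\dots,d_k\in B^{\op}$. Then $J(\ph)=(\ph(d_1),\dots,\ph(d_k))$ defines a smooth embedding of $\mathcal R$ in $(M_r)^k$, equivariant for conjugation by $U(r)$. The nearest point map is an equivariant retraction of an invariant open neighborhood of $J(\mathcal R)$ onto $J(\mathcal R)$. By Lemma~\ref{L_Approx}(1), there are $F$ and $\ep$ such that $J(\ph)$ lies in this neighborhood for every $(F,\ep)$-multiplicative $\ph\colon B^{\op}\to M_r$. We have obtained a continuous equivariant way of replacing such maps with elements of $\mathcal R$.

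Suppose that $f\colon X\to Y_0$ and that $f^*P$ passes $(B^{\op},F,\ep)$. Apply this replacement in local trivializations of $f^*P$. By equivariance, the results fit together. They give a continuous map $g\colon X\to Y_0$ and a continuous family of isomorphisms $L(P^*_{g(x)})\to L(P_{f(x)})$. The intertwiners form a line bundle $Q$ with $f^*P\cong g^*P^*\otimes Q$. So $f^*w=0$ by Lemma~\ref{L_Chiral}.
\end{proof}

\section{The construction}\label{S_Con}

We need language for families of finite dimensional representations.

\begin{definition}
Let $B$ be a unital C*-algebra and let $Y$ be a closed manifold, possibly a point. A \emph{$B$-bundle} over $Y$ is a vector bundle $V$ together with a unital homomorphism $\xi\colon B\to\End(V)$. Its fibers $\xi_y$ are representations of $B$. Finite dimensional representations are regarded as constant $B$-bundles. We write $\xi\simeq\xi'$ if $\xi$ and $\xi'$ are isomorphic to the two ends of a $B$-bundle over $Y\times[0,1]$, and we write $k\xi$ for the direct sum of $k$ copies of $\xi$.

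We call $\xi$ \emph{tame} if $\xi\oplus\xi'\simeq\omega$ for some $\xi'$ and some constant $\omega$. Let $\Gamma(B;Y)$ be the Grothendieck group of the homotopy classes of tame $B$-bundles, and let $\Gamma(B)=\Gamma(B;\mathrm{pt})$. A finite dimensional representation $\nu$ is \emph{cofinal} if for every finite dimensional representation $\omega$ there are $\omega'$ and $K$ with $\omega\oplus\omega'\simeq K\nu$.
\end{definition}

Tensoring with vector bundles preserves tameness and makes $\Gamma(B;Y)$ a $K^0(Y)$-module. Homotopic unital homomorphisms $B'\to B$ induce the same map $\Gamma(B;Y)\to\Gamma(B';Y)$. If $\nu$ is cofinal, then $[\xi]=[\xi']$ implies $\xi\oplus K\nu\simeq\xi'\oplus K\nu$ for some $K$.

Fix an abstract invariant $(G_0,u,G_1,\Delta,\lambda)$. We use the range theorem of Elliott \cite{El}, with the models of \cite[Section~13]{GLN}; see also \cite[Theorem~1.2 and Sections~2--4]{Li}.

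\begin{theorem}\label{T_Model}
There is a simple unital infinite dimensional C*-algebra $E$ with $\KT(E)\cong(G_0,u,G_1,\Delta,\lambda)$ which is the direct limit of a sequence, with unital injective connecting maps, of algebras of the form
\[
C=\bigl\{(f,a)\in C([0,1],D)\oplus H\colon f(0)=\beta_0(a),\ f(1)=\beta_1(a)\bigr\}.
\]
Here $D$ is finite dimensional, $H$ is a finite direct sum of algebras $\End(V)$ over connected finite CW complexes, and $\beta_0,\beta_1\colon H\to D$ are unital homomorphisms.
\end{theorem}

The cited results are stated for ordered groups. To apply them, give $G_0$ the cone $\{0\}\cup\{x\colon\lambda(x)>0\text{ on }\Delta\}$. This order is simple and weakly unperforated, and every state comes from a point of $\Delta$ by the Hahn-Banach Theorem.

\begin{lemma}\label{L_System}
The algebra $E$ is the closure of an increasing union of unital subhomogeneous subalgebras $C_n$ such that, for every $n$:
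\begin{enumerate}
\item $\Gamma(C_n)$ is finitely generated.
\item There are finitely many irreducible representations $\sigma_i\colon C_n\to M_{R_i}$ whose direct sum is cofinal, and injective homomorphisms $\eta_i\colon C_0(U_i)\otimes M_{R_i}\to C_{n+1}$ with orthogonal ranges and $U_i\neq\varnothing$, such that $c\,\eta_i(f\otimes x)=\eta_i(f\otimes\sigma_i(c)x)$ for all $c\in C_n$.
\item For all large $m$, every nonzero finite dimensional representation of $C_m$ restricts to a cofinal representation of $C_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider one algebra $C$ as in Theorem~\ref{T_Model}. Choose the following irreducible representations $\sigma_i$. For each simple summand of $D$, evaluate at $\frac12$. For each summand of $H$ over a complex of positive dimension, evaluate at a point of a top dimensional open cell, avoiding the finitely many points through which $\beta_0$ and $\beta_1$ factor. Finally, take each summand of $H$ over a point which is annihilated by both $\beta_0$ and $\beta_1$.

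Every irreducible representation of $C$ is either homotopic to some $\sigma_i$, or is one of the finitely many remaining point summands of $H$. The latter occur in the endpoint evaluations of $f$, which are homotopic to sums of the $\sigma_i$. So $\Gamma(C)$ is finitely generated and $\bigoplus_i\sigma_i$ is cofinal.

Each $\sigma_i$ is the center of a closed ball $B_i$ in the spectrum, of dimension zero in the last case, over which $C$ restricts to $C(B_i,M_{R_i})$ and whose interior defines an ideal $I_i$. Take these balls disjoint. Let $U_i$ be the concentric open ball of half the radius. Choose a continuous surjection $B_i\to B_i$ which fixes the boundary and sends $U_i$ to the center. Composition with these maps defines an injective unital endomorphism $\chi$ of $C$, and $\chi(c)$ is constant on $U_i$ with value $\sigma_i(c)$. Taking the balls small makes $\chi$ as close as we like to the identity on any given finite set.

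Do this for each algebra $C_n$ in Theorem~\ref{T_Model}, and replace the connecting map $\iota_n$ with $\iota_n\chi_n$. By approximate intertwining, the limit is still $E$ if the $\chi_n$ are successively chosen close enough to the identity. Then (2) holds with $\eta_i$ the restriction of $\iota_n$ to $C_0(U_i)\otimes M_{R_i}$. For large $m$, each $I_i$ is full in $C_m$. A nonzero finite dimensional representation of $C_m$ then contains, on restriction to $C_n$, a representation homotopic to $\sigma_i$ for every $i$. This proves (3).
\end{proof}

We fix these subalgebras, and suppress the inclusions between them. Since $E$ is simple and infinite dimensional, the least dimension of an irreducible representation of $C_m$ tends to infinity.

By Lemma~\ref{L_System}(1), the images of $\Gamma(C_m)\otimes\Q$ in $\Gamma(C_n)\otimes\Q$ are eventually constant as $m\to\infty$. Let $\Lambda_n\subseteq\Gamma(C_n)$ be the preimage of this eventual image. Then:
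\begin{enumerate}
\item[($\Lambda1$)] For all large $m$, restriction maps $\Gamma(C_m)$ into $\Lambda_n$.
\item[($\Lambda2$)] If $\alpha\in\Lambda_n$ and $m\geq n$, then some positive multiple of $\alpha$ is the restriction of an element of $\Lambda_m$.
\end{enumerate}
For ($\Lambda2$), lift a multiple of $\alpha$ to $\Gamma(C_{m'})$ with $m'$ very large, and apply ($\Lambda1$) to $m$. We write $\Lambda_nK^0(Y)$ for the $K^0(Y)$-submodule of $\Gamma(C_n;Y)$ generated by $\Lambda_n$.

\begin{definition}
A \emph{stage} over $C_n$ is a separable unital subhomogeneous C*-algebra $A$ with a surjection $\pi\colon A\to C_n$ such that, for every finite dimensional representation $\omega$ of $A$, there are finite dimensional representations $\omega'$ of $A$ and $\zeta$ of $C_n$ with $\omega\oplus\omega'\simeq\zeta\pi$. A nonzero $A$-bundle $\rho$ over $Y$ is \emph{admissible} if it is tame and some positive multiple of $[\rho]$ lies in $\pi^*(\Lambda_nK^0(Y))$.
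\end{definition}

The pair $(C_n,\mathrm{id})$ is a stage. All others will be obtained as follows.

\begin{lemma}\label{L_Attach}
Let $(A,\pi)$ be a stage over $C_n$, let $\ph\colon B\to A$ be a unital homomorphism, and let $\xi\colon B\to\End(P)$ be a nonzero $B$-bundle over $Y$. Let $q\geq1$, and let $\theta_0,\theta_1$ be tame $C_n$-bundles over $Y$ with $[\theta_1]-[\theta_0]\in\Lambda_nK^0(Y)$. Suppose we are given a homotopy
\[
q\xi\oplus\theta_0\pi\ph\simeq\theta_1\pi\ph.
\]
Then there are a C*-algebra $A^+$, surjections $\kappa\colon A^+\to A$ and $\rho\colon A^+\to\End(P)$, and a unital homomorphism $\ph^+\colon B\to A^+$, such that:
\begin{enumerate}
\item $\kappa\ph^+=\ph$ and $\rho\ph^+=\xi$.
\item $(A^+,\pi\kappa)$ is a stage, $\rho$ is admissible, and admissible $A$-bundles remain admissible when composed with $\kappa$.
\item $K_*(\kappa)\otimes\Z[\frac1q]$ is an isomorphism.
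\item Every irreducible representation of $A^+$ factors through $\kappa$, or is a fiber of $\rho$, or gives a fiber of the given homotopy when composed with $\ph^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V$ be the direct sum of $P\otimes\C^q$ and the vector bundle underlying $\theta_0$. Trivialize the homotopy along $[0,1]$. After replacing $\theta_1$ with an isomorphic $C_n$-bundle, we get a unital homomorphism $\Phi\colon B\to C([0,1],\End(V))$ with endpoints $(\xi\otimes1)\oplus\theta_0\pi\ph$ and $\theta_1\pi\ph$. Let $A^+$ consist of all
\[
(a,h,f)\in A\oplus\End(P)\oplus C([0,1],\End(V))
\]
such that $f(0)=(h\otimes1)\oplus\theta_0\pi(a)$ and $f(1)=\theta_1\pi(a)$. Let $\kappa$ and $\rho$ be the first two coordinate maps, and set $\ph^+=(\ph,\xi,\Phi)$. Parts (1) and (4) are clear.

The third coordinate is a homotopy $q\rho\oplus\theta_0\pi\kappa\simeq\theta_1\pi\kappa$. Together with the list of irreducible representations, this gives (2). The kernel of $\kappa$ is the mapping cone of $h\mapsto(h\otimes1)\oplus0$. This map induces multiplication by $q$ on $K^*(Y)$, which gives (3).
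\end{proof}

The last lemma of this section inserts a prescribed representation in a tracially small part of $E$.

\begin{lemma}\label{L_Insert}
Let $(A,\pi)$ be a stage over $C_n$, let $\omega$ be a finite dimensional representation of $A$, and let $\delta>0$. Then there are $m>n$ and a unital homomorphism $\psi\colon A\to C_m$, homotopic to $\pi$, such that $\ker(\psi)\subseteq\ker(\omega)$ and $\|\tau\psi-\tau\pi\|\leq\delta$ for all $\tau\in\T(C_m)$.
\end{lemma}

\begin{proof}
Use the notation of Lemma~\ref{L_System}(2), and put $\sigma=\bigoplus_i\sigma_i$. There are $K$ and a continuous path of representations $\gamma_t\colon A\to M_N$, with $N=K\dim(\sigma)$, such that $\gamma_0=K\sigma\pi$ and $\gamma_1$ contains $\omega$. Choose $K'\geq K$ with $2K/K'\leq\delta$.

Choose nonzero $u_i,v_i\in C_0(U_i)_+$ with $u_iv_i=v_i$. Put $b_i=\eta_i(v_i\otimes e_{11})$ and $w_{ij}=\eta_i(u_i\otimes e_{j1})$. The algebra $\overline{b_iEb_i}$ is infinite dimensional. So, for large $m$, there are mutually orthogonal nonzero positive elements $b_{ik}\in\overline{b_iC_mb_i}$ for $1\leq k\leq K'$. Since $E$ is simple, after increasing $m$ there is a nonzero product $z$ of all the $b_{ik}$ with elements of $C_m$ inserted between them. Then $z^*z$ is Cuntz subequivalent in $C_m$ to each $b_{ik}$. Let $b$ be a norm one multiple of $(z^*z-\ep)_+$, for small $\ep>0$. By \cite[Proposition~2.4]{Ro}, there are $y_{ik}\in C_m$ with $y_{ik}^*y_{ik}=b$ and $y_{ik}y_{ik}^*\in\overline{b_{ik}C_mb_{ik}}$.

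The elements $x_{ijk}=w_{ij}y_{ik}$ satisfy
\[
x_{ijk}^*x_{i'j'k'}=\delta_{ii'}\delta_{jj'}\delta_{kk'}\,b
\qquad\text{and}\qquad
c\,x_{ijk}=\sum_l\sigma_i(c)_{lj}\,x_{ilk}\quad(c\in C_n).
\]
For a triple index $\alpha$, let $x_\alpha=s_\alpha b^{1/2}$ be the polar decomposition in $C_m^{**}$. The formula $f\otimes e_{\alpha\beta}\mapsto s_\alpha f(b)s_\beta^*$ defines a homomorphism from $C_0((0,1])\otimes M_{K'\dim(\sigma)}$ to $C_m$. Restricting to the indices with $k\leq K$, we get $\eta\colon C_0((0,1],M_N)\to C_m$ such that
\[
\pi(a)\eta(g)=\eta(\gamma_0(a)g)\qquad\text{and}\qquad|\tau(\eta(g))|\leq(K/K')\|g\|
\]
for all $a$, $g$, and $\tau\in\T(C_m)$. Since $\|b\|=1$, we have $\eta(g)\neq0$ whenever $g(1)\neq0$.

Define $\psi(a)=\pi(a)+\eta\bigl(t\mapsto\gamma_t(a)-\gamma_0(a)\bigr)$. The first relation and its adjoint show that $\psi$ is a unital homomorphism, and the second gives the estimate on traces. Replacing $\gamma_t$ with $\gamma_{st}$, for $s\in[0,1]$, gives a homotopy to $\pi$. Finally, $\psi(a)\eta(g)=\eta\bigl(t\mapsto\gamma_t(a)g(t)\bigr)$, so $\psi(a)=0$ implies $\gamma_1(a)=0$.
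\end{proof}

\section{The main step}\label{S_Main}

We now pass from one stage to the next. The first proposition continues the given bundles in the form required by Lemma~\ref{L_Persist}, while controlling K-theory, ideals, and traces. The second creates a new obstruction.

\begin{proposition}\label{P_Step}
Let $(A,\pi)$ be a stage over $C_n$, and let $\rho_1,\dots,\rho_s$ be admissible $A$-bundles over $Y_1,\dots,Y_s$, with $s\geq0$. Let $\delta>0$, let $g,R\geq1$, let $p$ be a prime, and let $S\subseteq A_+\setminus\{0\}$ be finite. Then there are a stage $(A',\pi')$ over some $C_m$ with $m>n$, a unital homomorphism $\ph\colon A\to A'$, and admissible $A'$-bundles $\rho_i'$ over $Y_i\times(S^2)^{M_i}$, such that:
\begin{enumerate}
\item $\rho_i'\ph=\rho_i\oplus(\xi_i\otimes L_i)$, where $\xi_i$ is an $A$-bundle over $Y_i$, $M_i\geq g\rank(\rho_i)\rank(\xi_i)$, and $L_i$ is a line bundle over $(S^2)^{M_i}$ with $c_1(L_i)^{M_i}\neq0$.
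\item $\pi'\ph$ is homotopic to $\pi$, and $\|\tau\pi'\ph-\tau\pi\|\leq\delta$ for all $\tau\in\T(C_m)$.
\item $K_*(\pi')\otimes\Z[\frac1p]$ is an isomorphism.
\item $\ph(a)$ is full for every $a\in S$.
\item For every $\tau'\in\T(A')$ there is $\tau\in\T(C_n)$ with $\|\tau'\ph-\tau\pi\|\leq5\delta$.
\item Every irreducible representation of $A'$ has dimension at least $R$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{L_Insert} to a representation which is nonzero on every element of $S$, getting $\psi\colon A\to C_m$. Increase $m$ so that $\psi(a)$ is full for $a\in S$ and all irreducible representations of $C_m$ have dimension at least $R$. By Lemma~\ref{L_System}(3) and ($\Lambda1$), there is a cofinal representation $\nu$ of $C_m$ with $[\nu]\in\Lambda_m$ whose restriction to $C_n$ is also cofinal. Then $\nu\psi\simeq\nu\pi$ is cofinal for $A$.

We treat each $\rho=\rho_i$ separately, dropping the index $i$.

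\emph{Step 1: the new bundle.}
By admissibility and ($\Lambda2$), there are $k\geq1$ and $\beta_0\in\Lambda_mK^0(Y)$ with $k[\rho]=\psi^*\beta_0$. Let $\alpha_0\in\Gamma(C_m)$ be the restriction of $\beta_0$ to a point. Since $\nu$ is cofinal, we can choose $N\geq1$ such that $\alpha_0+(N-1)[\nu]$ is the class of a representation and
\begin{equation}\label{E_N}
k\rank(\rho)\leq\delta N\dim(\nu).
\end{equation}
Put $\xi=(k-1)\rho\oplus N\nu\psi$, and choose $M\geq g\rank(\rho)\rank(\xi)$. Let $L$ be the exterior tensor product of $M$ line bundles of degree $k$ over $S^2$. Then $c_1(L)^M\neq0$. Also $[L]=1+ky$ for some $y\in K^0((S^2)^M)$ of rank zero, since this is true on each factor.

Set $Y'=Y\times(S^2)^M$ and $\widetilde\rho=\rho\oplus(\xi\otimes L)$. This $A$-bundle is tame, and
\[
[\widetilde\rho]=[\rho]+(k-1)(1+ky)[\rho]+N[L][\nu\psi]=\psi^*\beta,
\]
where
\[
\beta=\bigl(1+(k-1)y\bigr)\beta_0+N[L][\nu]\in\Lambda_mK^0(Y').
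\]

\emph{Step 2: a multiple of $\beta$ is the class of a bundle.}
We can write
\[
\beta=\alpha_0+N[\nu]+\sum_lx_l\bigl([\alpha_l^+]-[\alpha_l^-]\bigr),
\]
with representations $\alpha_l^\pm$ of $C_m$ and classes $x_l\in K^0(Y')$ of rank zero. Let $d=\dim(Y')$. Every element of $K^0(Y')$ of rank $d$ is the class of a vector bundle. For any $q_0\geq1$,
\begin{align*}
q_0\beta={}&[\nu]+q_0\bigl(\alpha_0+(N-1)[\nu]\bigr)+\sum_l\bigl((d+q_0x_l)[\alpha_l^+]+(d-q_0x_l)[\alpha_l^-]\bigr)\\
&+\Bigl((q_0-1)[\nu]-d\sum_l\bigl([\alpha_l^+]+[\alpha_l^-]\bigr)\Bigr).
\end{align*}
Take $q_0$ to be a power of $p$ so large that the last term is the class of a representation. Then $q_0\beta=[\theta]$ for a tame $C_m$-bundle $\theta$ which has $\nu$ as a direct summand.

\emph{Step 3: a controlled homotopy.}
The $A$-bundles $\mathbf a=q_0\widetilde\rho$ and $\mathbf b=\theta\psi$ have the same class in $\Gamma(A;Y')$. So $\mathbf a\oplus K_0\nu\psi\simeq\mathbf b\oplus K_0\nu\psi$ for some $K_0\geq1$. Now $\mathbf b$ has $\nu\psi$ as a direct summand. So does $d\mathbf a$, because $L^{\oplus d}$ has a nowhere vanishing section over $Y'$. With $K=dK_0$, it follows that
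\[
\mathbf a\oplus K\mathbf a\simeq\mathbf b\oplus K\mathbf a
\qquad\text{and}\qquad
\mathbf a\oplus K\mathbf b\simeq\mathbf b\oplus K\mathbf b.
\]
Let $j\geq2K+2$ be a power of $p$ with $(K+1)/j\leq\delta$. Starting from $j\mathbf a$, change the summands to $\mathbf b$ one at a time. At each move, the other $j-1$ summands include $K$ copies of $\mathbf a$ or $K$ copies of $\mathbf b$, so one of the two homotopies above applies. This gives a homotopy
\begin{equation}\label{E_Htpy}
jq_0\widetilde\rho\simeq j\theta\psi
\end{equation}
in which only $K+1$ of the $j$ summands move at any time.

The fibers of $\mathbf b$ factor through $\psi$, and the fibers of $\widetilde\rho$ have the form $k\rho_x\oplus N\nu\psi$ with $x\in Y$. Using (\ref{E_N}), we see that every fiber of $\widetilde\rho$, and every fiber of the homotopy (\ref{E_Htpy}), has the form
\begin{equation}\label{E_Fiber}
\zeta\psi\oplus\omega,\qquad\zeta\neq0,\qquad\dim(\omega)\leq2\delta\bigl(\dim(\zeta)+\dim(\omega)\bigr),
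\end{equation}
for representations $\zeta$ of $C_m$ and $\omega$ of $A$.

\emph{Step 4: the new stage.}
Start with the stage $(C_m,\mathrm{id})$ and the homomorphism $\psi$. Apply Lemma~\ref{L_Attach} once for each $i$, using the $A$-bundle $\widetilde\rho$, the integer $q=jq_0$, the bundles $\theta_0=0$ and $\theta_1=j\theta$, and the homotopy (\ref{E_Htpy}). We get $(A',\pi')$, $\ph$, and admissible bundles $\rho_i'$, with $\pi'\ph=\psi$. Parts (1) and (2) hold by construction, and (3) holds because each $q$ is a power of $p$.

By Lemma~\ref{L_Attach}(4), every irreducible representation of $A'$ has the form (\ref{E_Fiber}) when composed with $\ph$. This gives (4) and (6). The normalized trace of (\ref{E_Fiber}) is within $4\delta$ of $\tr\circ\zeta\psi$, and so within $5\delta$ of $\tr\circ\zeta\pi$. Thus (5) holds for the extreme tracial states of $A'$. The set of $\tau'$ for which it holds is convex and weak* compact, so (5) holds in general.
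\end{proof}

If $\rho$ is an $A$-bundle and $e\in M_j(A)$ is a projection, we also write $\rho(e)$ for the vector bundle which is the range of $\rho(e)$. Thus $\rho$ induces a unital homomorphism $eM_j(A)e\to\End(\rho(e))$.

\begin{proposition}\label{P_Plant}
Let $A,\pi,\rho_1,\dots,\rho_s,\delta,g$ be as in Proposition~\ref{P_Step}. Let $e\in M_j(A)$ be a projection with $0<\tau(\pi(e))\leq1$ for some $\tau\in\T(E)$. Then there are a stage $(A',\pi')$, a unital homomorphism $\ph$, and admissible bundles $\rho_i'$ satisfying (1) and (2) of that proposition, together with a further admissible bundle $\rho_{s+1}'$ such that $\rho_{s+1}'(\ph(e))$ is obstructed for some test $((A')^{\op},F,\ep)$.
\end{proposition}

\begin{proof}
Take $l$ so large that $\pi(e)$ is full in $M_j(C_l)$ and $\Gamma(C_l)$ restricts into $\Lambda_n$. Some extreme tracial state of $C_l$ has value at most $1$ on $\pi(e)$. Restrict the corresponding irreducible representation to $C_n$. We get a representation $\zeta$ with $[\zeta]\in\Lambda_n$ such that $t=\dim(\zeta)$ and $t'=\rank(\zeta\pi(e))$ satisfy $1\leq t'\leq t$.

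Apply Proposition~\ref{P_Step} with $R=tr_0+1$, getting a stage $(A'',\pi'')$ over $C_m$ and $\ph''\colon A\to A''$. By ($\Lambda2$), there are $q\geq2$ and representations $\zeta_0,\zeta_1$ of $C_m$ such that $[\zeta_1]-[\zeta_0]$ lies in $\Lambda_m$ and restricts to $q[\zeta]$. Add to both a large multiple of a representation of $C_m$ whose restriction to $C_n$ is cofinal. Then $q\zeta\oplus\zeta_0|_{C_n}\simeq\zeta_1|_{C_n}$.

Since $\pi''\ph''$ is homotopic to $\pi$, Lemma~\ref{L_Attach} applies to $\ph''$, with $\xi=\zeta\pi\otimes P_0$, $\theta_0=\zeta_0\otimes P_0$, and $\theta_1=\zeta_1\otimes P_0$. Let $A'$ be the resulting stage, let $\ph=(\ph'')^+$, and let $\rho_{s+1}'\colon A'\to\End(\C^t\otimes P_0)$ be the new bundle. Compose the other bundles with $\kappa$. Conditions (1) and (2) are preserved.

By Lemma~\ref{L_Attach}(4) and the choices of $R$ and $q$, every irreducible representation of $A'$ of dimension at most $tr_0$ is a fiber of $\rho_{s+1}'$. Since $\rho_{s+1}'(\ph(e))\cong\C^{t'}\otimes P_0$, Proposition~\ref{P_Seed} provides the test.
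\end{proof}

\section{Nuclear C*-algebras not isomorphic to their opposite algebras}\label{S_Thm}

We begin with the basic example, which uses only Sections~\ref{S_Pre} and~\ref{S_Obs}.

\begin{theorem}\label{T_AH}
There is a simple separable unital AH algebra $A$, with a unique tracial state, for which there is no unital homomorphism $A^{\op}\to A$. In particular, $A\not\cong A^{\op}$.
\end{theorem}

\begin{proof}
Put $A_0=\End(P_0)$. By Proposition~\ref{P_Seed}, $P_0$ is obstructed for some test $(A_0^{\op},F,\ep)$. Suppose that we have $A_k=\End(P_k)$, with $P_k$ obstructed for this test. Choose a direct sum of point evaluations $\omega_k\colon A_k\to M_{N_k}$ which is nonzero on each element of a prescribed finite set of nonzero positive elements, and with $N_k\geq2^k\rank(P_k)$. Choose $M$ and $L$ as in Lemma~\ref{L_Persist}, with $W$ trivial of rank $N_k$. Then $P_{k+1}=P_k\oplus(\C^{N_k}\otimes L)$ is obstructed for the same test. Define $A_k\to A_{k+1}=\End(P_{k+1})$ by
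\[
a\mapsto a\oplus(\omega_k(a)\otimes1_L).
\]

The prescribed elements become full, so by Remark~\ref{R_Simple} we can make $A=\varinjlim A_k$ simple. The restriction to $A_k$ of any tracial state of $A$ is within $2^{1-k}$ of $\tr\circ\omega_k$, so the tracial state is unique. A unital homomorphism $A^{\op}\to A$ would restrict to one from $A_0^{\op}$. By Lemma~\ref{L_Approx}(2), there would be an $(F,\ep)$-multiplicative map $A_0^{\op}\to\End(P_k)$ for some $k$. This is impossible, since $P_k$ is obstructed.
\end{proof}

\begin{theorem}\label{T_Range}
Let $(G_0,u,G_1,\Delta,\lambda)$ be any abstract invariant. Then there is a simple separable unital ASH algebra $A$ such that:
\begin{enumerate}
\item $\KT(A)\cong(G_0,u,G_1,\Delta,\lambda)$.
\item If $e\in M_j(A)$ is a nonzero projection with $\tau(e)\leq1$ for some $\tau\in\T(A)$, then there is no unital homomorphism $A^{\op}\to eM_j(A)e$.
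\end{enumerate}
In particular, $A$ is nuclear and stably finite, satisfies the UCT, and admits no unital homomorphism from $A^{\op}$.
\end{theorem}

\begin{proof}
Let $E$ and $C_n$ be as in Section~\ref{S_Con}. We construct stages $(A_k,\pi_k)$ over $C_{n_k}$ and unital homomorphisms $\ph_k\colon A_k\to A_{k+1}$. Each $A_k$ comes with a finite list of admissible bundles and a finite list of \emph{obstructions}. An obstruction consists of a listed bundle $\rho$, a projection $e\in M_j(A_k)$, and a test $(B,F,\ep)$ for which $\rho(e)$ is obstructed. We start with $A_1=C_1$ and empty lists.

At step $k$, we apply Proposition~\ref{P_Step} or Proposition~\ref{P_Plant} to the listed bundles. We take $\delta=\delta_k=2^{-k}$, and we take $g\geq j^2\card(F)$ for every listed obstruction. Proposition~\ref{P_Step}(1) gives
\[
\rho'(\ph_k(e))=\rho(e)\oplus(\xi(e)\otimes L),
\qquad
M\geq\card(F)\rank(\rho(e))\rank(\xi(e)).
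\]
By Lemma~\ref{L_Persist}, this bundle is obstructed for the same test. So every obstruction continues to $A_{k+1}$, with $\rho'$ and $\ph_k(e)$ in place of $\rho$ and $e$.

When $k$ is even, we use Proposition~\ref{P_Step}. We take $p=2$ if $4$ divides $k$ and $p=3$ otherwise, and we choose the sets $S$ as in Remark~\ref{R_Simple}.

When $k$ is odd, we use Proposition~\ref{P_Plant}, and add the new bundle and obstruction to the lists. The projections are chosen as follows. Call a projection $e$ over $A_l$ \emph{small} if $0<\tau(\pi_l(e))\leq1$ for some $\tau\in\T(E)$. The unit is small. Images of small projections are small, by Proposition~\ref{P_Step}(2). Each $A_l$ has only countably many Murray-von Neumann classes of projections over it. By a diagonal enumeration, we arrange that for every $l$ and every class of small projections over $A_l$, the image of a representative is used at some odd step $k\geq l$.

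Let $A=\varinjlim A_k$, which is a simple separable unital ASH algebra. Write $\ph_{l,k}\colon A_k\to A_l$ for the connecting maps, and $\mu_k$ for the restriction to $A_k$ of a tracial state $\mu$ of $A$.

\emph{K-theory.}
Since $\pi_{k+1}\ph_k$ is homotopic to $\pi_k$, the maps $K_*(\pi_k)$ induce a homomorphism $\Pi\colon K_*(A)\to K_*(E)$ with $\Pi([1])=[1]$. Infinitely many of the $K_*(\pi_k)$ become isomorphisms after inverting $2$, and infinitely many do so after inverting $3$. Hence the kernel and cokernel of $\Pi$ are both $2$-primary and $3$-primary torsion groups. So $\Pi$ is an isomorphism.

\emph{Traces.}
By Proposition~\ref{P_Step}(2), for $k\leq l$ and $\tau\in\T(C_{n_l})$ we have
\begin{equation}\label{E_Tr}
\|\tau\pi_l\ph_{l,k}-\tau\pi_k\|\leq\delta_k+\dots+\delta_{l-1}\leq2\delta_k.
\end{equation}
Thus, for $\tau\in\T(E)$ and fixed $k$, the tracial states $\tau\pi_l\ph_{l,k}$ converge in norm as $l\to\infty$, uniformly in $\tau$. The limits define $\widehat\tau\in\T(A)$ with $\|\widehat\tau_k-\tau\pi_k\|\leq2\delta_k$. The map $\tau\mapsto\widehat\tau$ is affine and weak* continuous. Homotopy invariance gives $\widehat\tau(x)=\tau(\Pi(x))$ for $x\in K_0(A)$.

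If $\tau,\tau'\in\T(E)$ have the same image, then $\|(\tau-\tau')|_{C_{n_k}}\|\leq4\delta_k$ for all $k$, because $\pi_k$ is surjective. So $\tau=\tau'$.

Now let $\mu\in\T(A)$. For even $l$, Proposition~\ref{P_Step}(5) gives $\tau^{(l)}\in\T(C_{n_l})$ with $\|\mu_l-\tau^{(l)}\pi_l\|\leq5\delta_l$. By (\ref{E_Tr}), $\|\mu_k-\tau^{(l)}\pi_k\|\leq7\delta_k$ for $k\leq l$. Extend the $\tau^{(l)}$ to states of $E$, and let $\tau$ be a weak* cluster point. Then $\tau\in\T(E)$ and $\|\mu_k-\widehat\tau_k\|\leq9\delta_k$ for all $k$. Hence $\mu=\widehat\tau$. This proves (1).

\emph{The opposite algebra.}
Let $e$ be as in (2). Since $A$ is simple, its tracial states are faithful. By what we have just proved, $e$ is equivalent to the image of a small projection. So we may assume that $e$ is the image of a projection $e_k\in M_j(A_k)$ used at an odd step $k$. Put $e_l=\ph_{l,k}(e_k)$. There is a test $(A_{k+1}^{\op},F,\ep)$ such that, for every $l>k$, some listed $A_l$-bundle $\rho$ has $\rho(e_l)$ obstructed for this test.

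A unital homomorphism $A^{\op}\to eM_j(A)e=\varinjlim e_lM_j(A_l)e_l$ would give one from $A_{k+1}^{\op}$. By Lemma~\ref{L_Approx}(2), for large $l$ we would get an $(F,\ep)$-multiplicative map
\[
A_{k+1}^{\op}\longrightarrow e_lM_j(A_l)e_l\longrightarrow\End(\rho(e_l)).
\]
This contradiction proves (2).

Finally, direct limits of separable type~I algebras are nuclear and satisfy the UCT, and a simple unital algebra with a tracial state is stably finite.
\end{proof}

\begin{theorem}\label{T_Morita}
No algebra $A$ as in Theorem~\ref{T_Range} is Morita equivalent to $A^{\op}$. For each abstract invariant, there are uncountably many such algebras, no two of which are Morita equivalent.
\end{theorem}

\begin{proof}
A Morita equivalence gives an isomorphism $\alpha\colon A^{\op}\otimes\mathcal K\to A\otimes\mathcal K$, where $\mathcal K$ is the algebra of compact operators. Put $e=\alpha(1\otimes e_{11})$ and $e'=\alpha^{-1}(1\otimes e_{11})$. Then $A^{\op}\cong e(A\otimes\mathcal K)e$. Also $A\cong e'(A^{\op}\otimes\mathcal K)e'$. Taking opposites, and regarding $e'$ as a projection over $A$ by transposition, we get $A^{\op}\cong e'(A\otimes\mathcal K)e'$.

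Let $\tau\in\T(A)$, extended to $A\otimes\mathcal K$. Theorem~\ref{T_Range}(2) forces $\tau(e)>1$. But then $\tau(e)^{-1}\tau\circ\alpha$ is the extension of a tracial state of $A^{\op}$, and its value on $e'$ is $\tau(e)^{-1}<1$. This contradicts Theorem~\ref{T_Range}(2) for $e'$.

Next, let $B_2,B_3,\dots$ be any sequence of algebras as in Theorem~\ref{T_Range}. They are nuclear and have no nonzero finite dimensional representations. Repeat the construction with one addition. Before step $k\geq2$, choose a listed bundle $\rho$ and a test $(B_k,F,\ep)$ for which $\rho(1)$ is obstructed, and add this obstruction to the list. This only increases the later values of $g$. By Lemma~\ref{L_Approx}(2), the resulting algebra admits no unital homomorphism from any $B_k$. So there are uncountably many isomorphism classes. A separable unital C*-algebra has, up to isomorphism, only countably many unital algebras Morita equivalent to it, since these are corners of its matrix algebras. So there are uncountably many Morita equivalence classes.
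\end{proof}

\begin{remark}
Take $G_0=\Z$, $u=1$, $G_1=0$, and $\Delta$ a point. The positive cone of $K_0(A)$ is then necessarily $\Z_{\geq0}$. So $A$ has the full Elliott invariant of $Z$, and has no nontrivial projections. This answers Question~7.3 of \cite{PV2}. Taking $G_0=\Z[\frac1q]$ instead, for any prime $q$, gives the K-groups requested in Question~7.2 there.
\end{remark}

\begin{remark}
Full and reduced C*-algebras of groupoids are isomorphic to their opposites \cite{BS}. So none of our algebras is an untwisted groupoid C*-algebra.
\end{remark}

\section{Open questions}\label{S_Q}

Our proof shows that $A^{\op}$ has no unital homomorphism to $A$, and it uses very rapid dimension growth. We do not know how much regularity is compatible with the weaker conclusion $A\not\cong A^{\op}$.

\begin{question}
Is there a simple separable unital nuclear C*-algebra with stable rank one, or with real rank zero, which is not isomorphic to its opposite algebra?
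\end{question}

\begin{question}
In Theorem~\ref{T_Morita}, can one always make the ordered group $K_0(A)$ weakly unperforated, and so prescribe the full Elliott invariant?
\end{question}

Our methods do not address Question~7.4 of \cite{PV2}, which asks for a purely infinite example. By classification, a nuclear one would have to fail the UCT.

\end{document}
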